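\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\KK}{\mathbb K}
\newcommand{\OO}{\mathbb O}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\br}{\mathbf r}
\newcommand{\fC}{\mathfrak C}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\ve}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Hybrid sub-Weyl bounds in mean square]{Hybrid sub-Weyl bounds in mean square for $p$-power twists of cusp forms of integral and half-integral weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $g$ be a fixed holomorphic cusp form of integral or half-integral weight, let $\chi$ be a primitive character modulo $q=p^\gamma$, and put $\fC=q(1+|t|)$. For each $\kappa<1/3$ we prove that the sum of $|L(1/2+it,g\otimes\chi)|^2$ over about $\fC^{\kappa}$ neighbouring pairs $(\chi,t)$ is $O_{g,p,\kappa}(\fC^{2/3-2\delta})$, with $\delta=\delta(\kappa)>0$. In particular $L(1/2+it,g\otimes\chi)\ll_{g,p}\fC^{1/3-\delta}$. The proof uses neither Hecke operators nor an Euler product.
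\end{abstract}

\subjclass[2020]{11F66, 11F37, 11L07}
\keywords{$L$-functions, subconvexity, half-integral weight, Vinogradov's method}
\maketitle

\section{Introduction}

\subsection*{Backgrounds}
An $L$-function is said to satisfy the Weyl bound if it is at most the power $1/6+\ve$ of its analytic conductor on the critical line. In degree one, smaller exponents are known for the Riemann zeta function (see \cite{BI,Bou}) and, by the work of Mili\'cevi\'c \cite{Mil}, for characters modulo high powers of a fixed prime.

In degree two the Weyl bound in the $t$-aspect is due to Good \cite{Good}. He deduced it from an asymptotic formula for the second moment, which gives
\begin{equation}\label{good}
\int_{|u|\le t^{2/3}}|L(1/2+it+iu,g)|^2\,du\ll t^{2/3+\ve}.
\end{equation}
Jutila \cite{Jut,Jut2} found another proof through Farey fractions and Vorono\"i summation. Blomer and Mili\'cevi\'c \cite{BM} developed its $p$-adic counterpart and obtained the exponent $1/3$ for twists of conductor $q=p^\gamma$; see also Munshi and Singh \cite{MS}. The two aspects were combined by Gao, Luo and Qi \cite{GLQ}. For a newform $g$ of integral weight and level $M$, with $(p,2M)=1$, they proved
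\begin{equation}\label{glq}
L(1/2+it,g\otimes\chi)\ll_{g,\ve}(1+|t|)^{1/3+\ve}p^{(\gamma-\lfloor\gamma/3\rfloor)/2+\ve\gamma}.
\end{equation}
For hybrid Weyl bounds over imaginary quadratic fields see \cite{GLiQ}.

Estimates beyond the Weyl barrier for short sums of Fourier coefficients were obtained in \cite{HMQ,GM}. For the $L$-function itself, Holowinsky, Munshi, Sharma and Streipel \cite{HMSS} reached the exponent $1/3-1/174$ in the $t$-aspect for forms of level one. In half-integral weight, where there is no Euler product, K{\i}ral \cite{Kir} proved subconvexity in the $q$-aspect with an exponent slightly above $3/8$.

\subsection*{Main results}
Let $k\in\frac12\ZZ$ be positive, let $4\mid M$, and let $\xi$ be a character modulo $M$. Let $S_k(M,\xi)$ be the space of holomorphic cusp forms on $\Gamma_0(M)$ with automorphy factor $\xi(d)j^{2k}$, where $j$ is the automorphy factor of $\sum_n e(n^2z)$; see \cite{Shi}. Every holomorphic cusp form of integral weight, of any level and nebentypus, lies in such a space. For $g\in S_k(M,\xi)$ write
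\[
g(z)=\sum_{n\ge1}\lambda_g(n)n^{(k-1)/2}e(nz),\qquad L(s,g\otimes\chi)=\sum_{n\ge1}\frac{\lambda_g(n)\chi(n)}{n^s}.
\]
Throughout, $p\nmid M$ is a prime, $\chi$ is primitive modulo $q=p^\gamma$ with $\gamma\ge2$, $t$ is real, and
\[
\fC=q(1+|t|),\qquad 0\le\kappa<1/3,\qquad q_0=p^{\lfloor\kappa\gamma\rfloor}.
\]

\begin{thm}\label{thm1}
There is $\delta>0$, depending only on $\kappa$, such that
\begin{equation}\label{main}
\sum_{\chi'\,(\mathrm{mod}\,q_0)}\ \sum_{\substack{h\in\ZZ\\ |h|\le(1+|t|)^\kappa}}|L(1/2+it+ih,g\otimes\chi\chi')|^2\ll_{g,p,\kappa}\fC^{2/3-2\delta}.
\end{equation}
In particular, for an absolute constant $\delta>0$,
\begin{equation}\label{pointwise}
L(1/2+it,g\otimes\chi)\ll_{g,p}\big(q(1+|t|)\big)^{1/3-\delta}.
\end{equation}
\end{thm}

This follows from an estimate for finite sums, which allows an arbitrary additive twist.

\begin{thm}\label{thm2}
For $V\in C_c^\infty(0,\infty)$ and real $\omega$, put
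\[
S(\chi',h)=\sum_n\lambda_g(n)\chi\chi'(n)n^{it+ih}e(\omega n)V(n/N).
\]
There is $\delta>0$, depending only on $\kappa$, such that for $1\le N\le\fC^{1+\delta}$,
\[
\mathcal S:=\sum_{\chi'\,(\mathrm{mod}\,q_0)}\ \sum_{|h|\le(1+|t|)^\kappa}|S(\chi',h)|^2\ll N\fC^{2/3-2\delta}.
\]
The implied constant depends only on $g$, $p$, $\kappa$, the support of $V$, and bounds for finitely many derivatives of $V$.
\end{thm}

The first part of the proof follows \cite{Jut,Jut2,BM}, at the places $\infty$ and $p$ simultaneously. As in the trivial $\delta$-method \cite{AHLS}, we use far more fractions than are needed, so that no major arcs appear. After Cauchy's inequality and Poisson summation, the off-diagonal terms make up a bilinear form with phase proportional to $(y-y')^2/(x-x')$, and the trivial estimate for this form gives the Weyl bound. A M\"obius substitution turns the phase into a diagonal bilinear form in many monomials. We estimate it by Vinogradov's method, combined with the double large sieve and a second spacing count in the manner of Bombieri and Iwaniec \cite{BI}. This requires only an upper bound for the number of points $(x,y)$ in a small box.

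\subsection*{Comparison with earlier results}
For fixed $p$, Theorem \ref{thm1} improves \eqref{glq} in three ways. The exponent is below $1/3$. The bound holds for the sum of about $\fC^\kappa$ squared values. Half-integral weights are included. In the $t$-aspect, \eqref{main} saves a power over what \eqref{good} gives for intervals of length $t^\kappa$.

There are also limitations. Our $\delta$ is effective but very small, and \eqref{pointwise} does not improve the exponent of \cite{HMSS} in their setting. The implied constants depend on $p$, so \eqref{glq} is not superseded when $p$ is large and $\gamma$ is small. One would like \eqref{main} for all $\kappa\le2/3-2\delta$, which would be the Lindel\"of hypothesis on average beyond Good's range. We do not prove this.

\subsection*{Notation}
Let $\KK=\mathbb R\times\mathbb Q_p$ and $\OO=[-1,1]\times\ZZ_p$. The letter $v$ denotes one of the places $\infty,p$. For $x\in\KK$ put $|x|=(|x|_\infty,|x|_p)$; inequalities between pairs are componentwise. Let $\psi_\infty(x)=e(x)$, $\psi_p(x)=e(-\{x\}_p)$ and $\psi=\psi_\infty\psi_p$.

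Given $T\ge1$, put $\bQ=(Q_\infty,Q_p)=(T,q)$ and $Q=Tq$. An \emph{$s$-box} is a set $\{x\in\KK:|x-a|\le\bQ^{-s}\}$; its measure is $\asymp Q^{-s}$. Given also a large parameter $H$, we call $v$ \emph{large} if $Q_v>H^9$, and we put $\psi_H=\prod_{v\text{ large}}\psi_v$.

Implied constants may depend on $g,p,\kappa,V,\ve$ and the fixed parameters $\nu,d,\eta$ below. Exponents written $O(1)$ depend only on $\kappa,\nu,d$, and never on $\eta$. \emph{Negligible} means $O_A(Q^{-A})$ for every $A$.

\section{Preliminaries}

We shall use the classical bound
\begin{equation}\label{RS}
\sum_{n\le X}|\lambda_g(n)|^2\ll X,
\end{equation}
which follows from Parseval's identity and the boundedness of $(\mathrm{Im}\,z)^{k/2}g(z)$.

\subsection{The Vorono\"i summation}
For the next formula see \cite{DI}, and \cite[\S4.5]{IK} in integral weight.

\begin{lem}\label{voronoi}
Let $c,d\ge1$, $M\mid c$, $ad\equiv1\pmod c$ and $F\in C_c^\infty(0,\infty)$. Then
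\[
\sum_n\lambda_g(n)e\Big(\frac{an}c\Big)F(n)=\frac{2\pi\upsilon}{c}\sum_n\lambda_g(n)e\Big(-\frac{dn}c\Big)\int_0^\infty F(u)J_{k-1}\Big(\frac{4\pi\sqrt{nu}}c\Big)du,
\]
where $\upsilon$ is $\big(\frac cd\big)^{2k}$ times a number of modulus one depending only on $g$ and on $d$ modulo $M$.
\end{lem}

\subsection{Gaussian integrals and Weyl sums}
For $G\in C_c^\infty(\mathbb R)$ the integral $\int G(s)e(as^2+2bs)\,ds$ is $O_G((1+|a|+|b|)^{-1/2})$. For $a\ne0$ it equals
\begin{equation}\label{gauss}
\frac{e(\operatorname{sgn}(a)/8)}{\sqrt{2|a|}}\,e\Big(-\frac{b^2}a\Big)\int\widehat G(\zeta)e\Big(-\frac{b\zeta}a-\frac{\zeta^2}{4a}\Big)d\zeta .
\end{equation}
Similarly $\int_{1+p\ZZ_p}\psi_p(as^2+2bs)\,ds$ is $O((1+|a|_p+|b|_p)^{-1/2})$. It vanishes if $|b|_p>\max(|a|_p,p)$. For $|a|_p>p^2$ it equals
\begin{equation}\label{gaussp}
\mathfrak g(a)|a|_p^{-1/2}\psi_p(-b^2/a)\mathbf 1_{1+p\ZZ_p}(-b/a),
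\end{equation}
where $\mathfrak g(a)$ has modulus one and depends only on the square class of $a$.

Let $\theta_1,\theta_2,\theta_3\in\KK$ and $\Lambda=(1+B^3|\theta_3|_\infty)\max(1,|\theta_3|_p)$. Weyl's inequality, in the form given by \cite[Lemma 2.4 and \S2.8, Exercise 2]{Vau}, states that
\begin{equation}\label{weyl}
\sum_{j\le B}\psi(\theta_1j+\theta_2j^2+\theta_3j^3)\ll B^{1+\ve}\big(\Lambda^{-1}+B^{-1}+\Lambda B^{-3}\big)^{1/4}.
\end{equation}

\subsection{A mean value estimate}
Let $\Omega=\{\theta\in\KK^n:|\theta_i|\le\mathbf A_i\}$ and $\Omega^*=\{u\in\KK^n:|u_i|\le C\mathbf A_i^{-1}\}$, where $C\ge1$ is fixed. For a finite complex measure $\tau$ on $\KK^n$,
\begin{align}
\int_\Omega|\widehat\tau|^2&\ll|\Omega|\cdot(|\tau|\otimes|\tau|)\{(u,u'):u-u'\in\Omega^*\},\label{Fa}\\
\tau(u_0+\Omega^*)&\ll|\Omega|^{-1}\int_\Omega|\widehat\tau|\qquad\text{if }\tau\ge0.\label{Fb}
\end{align}
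Both follow by using Fej\'er kernels at $\infty$ and indicator functions of balls at $p$.

Fix $0<\nu\le1/60$ and an integer $d\ge2$. Let $\mathbf v(U,X)$ be the vector of the $3d+2$ non-constant monomials $U^aX^j$ with $0\le a\le2$ and $0\le j\le d$. For a measure $\mu$ on $\OO^2$ put $E\mu(\theta)=\int\psi(\theta\cdot\mathbf v)\,d\mu$. For the Haar measure $\mu_0$ on $\OO^2$, the classical estimates for polynomial oscillatory integrals and complete sums \cite[Chapters 1 and 2]{ACK} give
\[
E\mu_0(\theta)\ll\prod_v\big(1+\max_i|\theta_i|_v\big)^{-1/(2d)}.
\]
Hence, with $l_0=3d(d+1)$,
\begin{equation}\label{singular}
\int_{\KK^{3d+2}}|E\mu_0|^{2l_0}\ll1 .
\end{equation}
The following lemma is Vinogradov's iteration, carried out for a general measure.

\begin{lem}\label{mean}
Let $\mu\ge0$ be a measure on $\OO^2$ giving mass at most $H^{O(1)}Q^{-2\nu}$ to every product of two $\nu$-boxes. Let $l=dl_0$ and $\Omega=\{\theta:|\theta_i|\le\bQ\}$. Then
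\[
\int_\Omega|E\mu|^{2l}\ll H^{O(1)}Q^{4/\nu}.
\]
\end{lem}

What matters is that the exponent of $Q$ does not depend on $d$.

\begin{proof}
Put $r=\nu/(2d)$. For a Borel set $I$ contained in an $s$-box, let $\mu_I$ be $Q^s$ times the restriction of $\mu$ to $X\in I$. Let $\mathcal M_n(s)$ be the supremum of $\int_\Omega|E\mu_I|^{2n}$ over such $I$. We claim that, for $0\le s\le\nu/2$,
\begin{equation}\label{step}
\mathcal M_{n+l_0}(s)\ll H^{O(1)}Q^{-3\sum_{j=1}^dg_j}\mathcal M_n(s+r),\qquad g_j=\min(1,js+jr)-\min(1,js).
\end{equation}

Split $I$ into $O(Q^r)$ sets $I'$, each contained in an $(s+r)$-box. By H\"older's inequality it suffices to bound $\int_\Omega|E\mu_I|^{2l_0}|E\mu_{I'}|^{2n}$ for each $I'$. By \eqref{Fa}, this is $O(|\Omega|)$ times the $\mu_I^{2l_0}\otimes\mu_{I'}^{2n}$-measure of the solutions of
\begin{equation}\label{system}
\sum_{i\le2l_0}(-1)^i\mathbf v(U_i,X_i)+\sum_{i\le2n}(-1)^i\mathbf v(U_i',X_i')\in\Omega^*.
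\end{equation}
For fixed unprimed variables, \eqref{Fb} bounds the measure of the primed ones by $O(|\Omega|^{-1}\mathcal M_n(s+r))$.

It remains to measure the unprimed variables that can occur. Choose $X_*\in I'$ and write $X_i-X_*=\pi\tilde X_i$, with $|\pi|\asymp\bQ^{-s}$ and $\tilde X_i\in\OO$. By the binomial theorem, \eqref{system} persists, with a larger constant, when $X_*$ is subtracted from all $X_i$ and $X_i'$. Since $|X_i'-X_*|\ll\bQ^{-s-r}$, we obtain
\begin{equation}\label{coarse}
\Big|\sum_{i\le2l_0}(-1)^iU_i^a\tilde X_i^j\Big|\ll\bQ^{-g_j}\qquad(0\le a\le2,\ 1\le j\le d).
\end{equation}
In the coordinates $(U,\tilde X)$, the measure $\mu_I$ gives mass $\ll H^{O(1)}Q^{-\nu}$ to each product of two $\nu/2$-boxes. As $g_j\le dr=\nu/2$, moving each point within such a product only changes the constant in \eqref{coarse}. At the cost of a factor $H^{O(1)}$ we may therefore replace $\mu_I$ by $\mu_0$. By \eqref{Fb} and \eqref{singular}, the solutions of \eqref{coarse} have Haar measure $\ll Q^{-3\sum g_j}$. This proves \eqref{step}.

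Apply \eqref{step} for $s=0,r,\dots,(d-1)r$, and use $\mathcal M_0=|\Omega|\ll Q^{3d+2}$. The resulting exponent of $Q$ is
\[
2+3\sum_{j=1}^d\max(0,1-j\nu/2)\le2+3/\nu\le4/\nu.\qedhere
\]
\end{proof}

\subsection{A bilinear estimate}

\begin{prop}\label{bilinear}
Let $0<\nu\le1/60$ and $\rho=\nu/100$. There is $\sigma=\sigma(\nu)>0$ with the following property. Let $\Theta,x_0,x_0'\in\KK$ satisfy
\[
Q_v^{3/5}\ll|\Theta|_v\ll Q_v^{2/3},\qquad H^{-1}\ll|x_0-x_0'|_v\ll1
\]
at every large place. Let $(x_i,y_i)$ and $(x_j',y_j')$ be finite families in $\KK^2$ with
\[
|x_i-x_0|,\ |x_j'-x_0'|\ll H^{-2}\bQ^{-\rho},\qquad|y_i|,\ |y_j'|\ll1 .
\]
Suppose that each family has at most $\mathcal NQ^{-4\nu}$ members in any product of two $2\nu$-boxes. Then
\[
\sum_{i,j}\alpha_i\alpha_j'\,\psi_H\Big(-\Theta\frac{(y_i-y_j')^2}{x_i-x_j'}\Big)\ll H^{O(1)}\mathcal NQ^{-\rho-\sigma}\|\alpha\|_2\|\alpha'\|_2 .
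\]
\end{prop}

\begin{proof}
At each large place put $D=x_0-x_0'$ and
\[
X=\frac{x-x_0}{x-x_0'},\quad X'=\frac{x'-x_0'}{x'-x_0},\quad U=y(1-X),\quad U'=y'(1-X').
\]
Then $x-x'=D(1-XX')/((1-X)(1-X'))$, and hence
\begin{equation}\label{mehler}
D\,\frac{(y-y')^2}{x-x'}=\frac{U^2}{1-X}+\frac{U'^2}{1-X'}-\frac{U^2X'+2UU'+U'^2X}{1-XX'}.
\end{equation}
The first two terms are absorbed into $\alpha$ and $\alpha'$.

Take $d=\lceil1/\rho\rceil$ and expand $(1-XX')^{-1}$ up to $(XX')^{d-1}$. Rescale $X,X'$ by an element of size $\asymp\bQ^{-\rho}$, and $U,U'$ by a constant, so that all four lie in the unit ball. At a place that is not large, set all four equal to $0$. The remainder of the expansion contributes to the phase a function which is $O(HQ_v^{-4/3})$ together with its derivatives. It is therefore irrelevant at $p$, and at $\infty$ we remove it by a Fourier series in the four variables. What is left is
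\[
\sum_{i\le3d}\theta_i\,w_i(U,X)\,w_i'(U',X').
\]
Here the $w_i$ are distinct components of $\mathbf v$, so are the $w_i'$, and $|\theta_i|\le\bQ$. At large places the coefficient of $UX^j\cdot U'X'^j$ is $\gg Q_v^{3/5-2\rho j}$. Since $\sum_{0\le j<d}\max(0,3/5-2\rho j)\ge9/\nu$,
\begin{equation}\label{Pi}
\Pi:=\prod_{i,v}\max(1,|\theta_i|_v)\gg H^{-O(1)}Q^{9/\nu}.
\end{equation}

Let $\mu$ and $\mu'$ be $Q^\rho/\mathcal N$ times the counting measures of the two families, in the new coordinates. At large places, a product of two $\nu$-boxes confines $x$ to $O(1)$ $(\nu+\rho)$-boxes and $y$ to $O(1)$ $\nu$-boxes. Its preimage is thus covered by $H^{O(1)}Q^{2\nu-\rho}$ products of $2\nu$-boxes. So $\mu$ and $\mu'$ satisfy the hypothesis of Lemma \ref{mean}, and they have total mass at most $H^{O(1)}$.

Let $\mathcal B$ be our sum multiplied by $(Q^\rho/\mathcal N)^2$, and suppose first that $|\alpha_i|,|\alpha_j'|\le1$. Two applications of H\"older's inequality give
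\[
|\mathcal B|^{l^2}\ll H^{O(1)}\Big|\iint\psi\Big(\sum_i\theta_iu_iu_i'\Big)d\tau(u)\,d\tau'(u')\Big|.
\]
Here $|\tau|$ is at most the image of $\mu^l$ under $u_i=\sum_{n\le l}w_i(U_n,X_n)$, and similarly for $\tau'$. Let $\mathcal J$ be the $|\tau|\otimes|\tau|$-measure of the pairs $(u,\tilde u)$ with $|u_i-\tilde u_i|\ll\max(1,|\theta_i|)^{-1}$ for all $i$, and define $\mathcal J'$ likewise. The double large sieve bounds the square of the double integral by $O(\Pi\mathcal J\mathcal J')$.

We recall the proof of this, which works in $\KK$ as in $\mathbb R$. Let $\phi$ be the uniform probability density on the set $|u_i|\le c\max(1,|\theta_i|)^{-1}$, with $c$ a small constant. Then $\widehat\phi((\theta_iu_i')_i)\asymp1$ on the support of $\tau'$. The double integral equals $\int(\tau*\phi)G$, where
\[
G(u)=\int\psi\Big(\sum_i\theta_iu_iu_i'\Big)\widehat\phi((\theta_iu_i')_i)^{-1}d\tau'(u').
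\]
Now apply Cauchy's inequality. We have $\|\tau*\phi\|_2^2\ll\Pi\mathcal J$, and $\int_{|u|\ll1}|G|^2\ll\mathcal J'$ by \eqref{Fa}.

By \eqref{Fb} and Lemma \ref{mean}, both $\mathcal J$ and $\mathcal J'$ are $\ll H^{O(1)}Q^{4/\nu}/\Pi$. With \eqref{Pi} this gives $\mathcal B\ll H^{O(1)}Q^{-3\sigma}$ for $\sigma=1/(6l^2)$.

Finally, let $\alpha$ and $\alpha'$ have norm one with respect to the normalized counting measures. Split each at the height $Q^\sigma$. The bounded parts contribute $\ll H^{O(1)}Q^{2\sigma-3\sigma}$. The other parts have $L^1$-norm at most $Q^{-\sigma}$ and are estimated trivially. Thus $\mathcal B\ll H^{O(1)}Q^{-\sigma}$, which is the assertion.
\end{proof}

\section{Application of Vorono\"i summation}

Let $\eta>0$ be small in terms of $\kappa$, and put $T=t/2\pi$. Until \S\ref{conclusion} we assume that $Q$ is large and that
\begin{equation}\label{assume}
\gamma\ge4,\qquad T\ge q^{\eta/10},\qquad N\le Q^{1+\eta}.
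\end{equation}
Let $\beta$ be the largest even integer not exceeding $(2/3-\eta)\gamma$. Put
\[
K_\infty=T^{2/3-\eta},\quad K_p=p^\beta,\quad K=K_\infty K_p,\quad P=q/K_p,\quad\Delta=K_\infty/T,
\]
\[
J=Q/N,\quad R=N/K,\quad L=Q^{10},\quad Z=L^2J,\quad N^*=L^2K^2/N,\quad H=Q^{6\eta}.
\]
Our aim is the bound
\begin{equation}\label{aim}
\mathcal S\ll NKQ^\ve .
\end{equation}
The mean value theorem for Dirichlet polynomials and \eqref{RS} give $\mathcal S\ll(Q^\kappa+N)NQ^\ve$, so we may assume $N\ge K$. Note that
\begin{equation}\label{sizes}
1+J\ll Q^\eta J,\qquad JR\asymp Q^{1/3+\eta},\qquad JRK^{-1/2}\asymp Q^{3\eta/2}.
\end{equation}
Since $\chi$ is primitive, there is $\fa\in\ZZ_p^\times$ with $\chi(1+x)=\psi_p(\fa\log(1+x)/q)$ for $x\in p\ZZ_p$.

\subsection{The points}
Fix integers $1\le n_0,y_0<p$. A \emph{point} is an integer triple $z=(r,c,d)$ such that $c=M\ell$ with $\ell\in[L,2L]$ prime, and
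\[
rd\equiv P\ (\mathrm{mod}\ c),\qquad y_0^2rc\equiv\fa n_0\ (\mathrm{mod}\ p),\qquad u_z:=\frac{Qc}{r-\omega qc}\in[N/C_1,C_1N].
\]
Here $C_1$ is a large constant depending on the support of $V$. The point is \emph{reduced} if $0\le d<c$. Put $\br=(r-\omega qc,r)\in\KK$, and define $y_z,x_z\in\KK$ by
\begin{equation}\label{xy}
y_z^2=\frac{(Z,\fa n_0)}{\br c},\qquad x_z=-\Big(\frac{L^2}R,n_0\Big)\frac dc+\varpi y_z^2,\qquad\varpi=\Big(\frac\Delta2,\frac P{2\fa}\Big).
\end{equation}
We take $y_z$ negative at $\infty$ and congruent to $y_0$ modulo $p$ at $p$. Thus $|y_z|\asymp1$ and $|\varpi|\le\bQ^{-1/3}$. For $n\equiv n_0\pmod p$, let $s_n=(\sqrt{n/N^*},\sqrt{n/n_0})$, the second root lying in $1+p\ZZ_p$. Finally, let $\Theta=(K_\infty,p^{-\beta})\in\KK$.

\begin{lem}\label{transform}
Up to an error $O(Q^{-1})$, $S(\chi',h)$ is a sum of $O(1)$ expressions
\[
\frac{\iota(\chi',h)N^2\log L}{L^3K^{3/2}Q^{1/2}}\sum_{n\equiv n_0\,(p)}\lambda_g(n)\sum_{z\ \mathrm{reduced}}\epsilon_z\,\chi'(c\bar r)u_z^{ih}\,W_z\Big(\sqrt{\frac n{N^*}}\Big)\psi\big(\Theta(x_zs_n^2+2y_zs_n)\big).
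\]
Here $\iota(\chi',h)\ll1$, $|\epsilon_z|=1$, and $W_z(s)=W(s,|y_z|_\infty,u_z/N)$, where $W$ is smooth, has bounded derivatives, and is supported in a fixed compact subset of $(0,\infty)^3$. The data $n_0,y_0,\epsilon_z,W$ do not depend on $\chi'$ or $h$.
\end{lem}

The proof occupies the rest of this section.

\subsection{The dissection}
Let $f(u)=T\log u+\omega u$, and fix $w\in C_c^\infty(1,2)$ with integral $1$. Let $c=M\ell$ be as above. Up to a factor of modulus one,
\[
\chi\chi'(n)=q^{-1/2}\sum_{b\,(\mathrm{mod}\,q)}\overline{\chi\chi'}(b)e(-bn/q).
\]
For each $b$ and $n$ we insert the identity
\[
\frac{Mp}{\varphi(Mp)}\,\frac N{cK}\sum_{(a,cp)=1}w\Big(\frac N{K_\infty}\Big(f'(n)-\frac bq-\frac a{cK_p}\Big)\Big)=1+O(R/L).
\]
The error contributes $O(Q^{-1})$. Put $r=bc+Pa$, and use $r$ and $a$ as the variables of summation. Then $(r,cp)=1$, while $a$ runs over the units modulo $cK_p$ with $Pa\equiv r\pmod c$. Since $q_0\mid P$,
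\[
\overline{\chi\chi'}(b)=\chi\chi'(c\bar r)\,\bar\chi(1-Pa/r).
\]
The sum over $n$ is $\sum_n\lambda_g(n)e(an/cK_p)F(n)$, where
\[
F(u)=V\Big(\frac uN\Big)u^{ih}\,w\Big(\frac N\Delta\Big(\frac1u-\frac1{u_z}\Big)\Big)e\Big(T\log u-\frac{Tu}{u_z}\Big).
\]
This vanishes unless $u_z\asymp N$.

Apply Lemma \ref{voronoi} with modulus $cK_p$. Since $K_p$ is a square and $4\mid M\mid c$, the factor $\upsilon$ depends only on $c$ and on $a$ modulo $c$. It is therefore constant when $r$ and $c$ are fixed. With $d\equiv P\bar r\pmod c$, reciprocity gives
\begin{equation}\label{recip}
e\Big(-\frac{\bar an}{cK_p}\Big)=\psi\Big(-\frac{dn}{cK_p}\Big)\psi_p\Big(\frac n{acK_p}\Big).
\end{equation}

\subsection{Evaluation of the character sum}
As $pq\mid P^3$, only two terms of the $p$-adic logarithm matter. The sum over $a$ is
\[
\sideset{}{^*}\sum_{a\,(\mathrm{mod}\,p^\beta)}\psi_p\Big(p^{-\beta}\Big(\frac{\fa a}r+\frac n{ac}+\frac{\fa Pa^2}{2r^2}\Big)\Big).
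\]
Write $a=a_0+p^{\beta/2}a_1$. Since $p^{\beta/2}\mid P$, summation over $a_1$ forces $\fa ca_0^2\equiv nr\pmod{p^{\beta/2}}$. So the sum vanishes if $p\mid n$. Otherwise we may lift $a_0$ to an exact root, and the sum equals
\begin{equation}\label{charsum}
K_p^{1/2}\sum_{\varsigma\in\ZZ_p,\ \varsigma^2=\fa n/(rc)}\psi_p\Big(p^{-\beta}\Big(2\varsigma+\frac{Pn}{2rc}\Big)\Big).
\end{equation}
We sort the terms according to $n\equiv n_0$ and $\varsigma\equiv y_0\pmod p$. Then $\varsigma$ is the $p$-component of $y_zs_n$, and $Pn/(2rc)$ is the $p$-component of $\varpi y_z^2s_n^2$.

\subsection{Evaluation of the integral}
Put $s=\sqrt{n/N^*}$ and $y=|y_z|_\infty$, and substitute $u=u_z(1-\Delta\zeta)^2$. Then $\zeta$ is positive and $\asymp1$ on the support of $F$. The argument of the Bessel function is $4\pi K_\infty sy(1-\Delta\zeta)$, and
\[
T\log u-Tu/u_z=T\log u_z-T-2T\Delta^2\zeta^2+O(T\Delta^3).
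\]
Since $T\Delta^3\le1$, the last term can be put into the weight function.

By \eqref{assume}, $T\Delta^2$ is at least a fixed positive power of $Q$. Repeated integration by parts shows that the terms with $s$ outside a fixed compact subset of $(0,\infty)$ are negligible in total. For $s\asymp1$ write $J_{k-1}(2\pi x)=x^{-1/2}\sum_\pm e(\pm x)J_\pm(x)$, with $x^jJ_\pm^{(j)}(x)\ll_j1$. The plus sign gives no stationary point and is negligible. For the minus sign, the phase is, apart from $T\log u_z-T$,
\[
-2K_\infty sy+T\Delta^2(-2\zeta^2+2sy\zeta).
\]
By \eqref{gauss}, the integral equals, up to a negligible error,
\begin{equation}\label{integral}
\frac N{\sqrt{TK_\infty}}\,u_z^{ih}\,e\Big(T\log u_z-T-2K_\infty sy+\frac12K_\infty\Delta s^2y^2\Big)\,W\Big(s,y,\frac{u_z}N,h\Delta\Big),
\end{equation}
where $W$ has bounded derivatives.

As $h\Delta\ll T^{\kappa-1/3}$, a Taylor expansion of bounded length separates the last variable, with negligible error. Combining \eqref{recip}--\eqref{integral} and averaging over the primes $\ell$ proves Lemma \ref{transform}.\qed

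\section{Application of Cauchy inequality and Poisson summation}

Write $\mathcal S^{1/2}=\sum\mathfrak c(\chi',h)S(\chi',h)$ with $\sum|\mathfrak c|^2=1$. For one of the expressions in Lemma \ref{transform}, put
\[
\alpha_z=\epsilon_z\sum_{\chi',h}\mathfrak c(\chi',h)\iota(\chi',h)\chi'(c\bar r)u_z^{ih},
\]
and extend $\alpha_z$ to all points by periodicity in $d$ modulo $c$.

Divide the points into $O(Q^\kappa)$ \emph{classes}, by fixing $r\bar c$ modulo $q_0$ and an interval of length $T^{-\kappa}$ for $u_z/N$. Each class contains $O(ZQ^{-\kappa})$ reduced points. Let $\fb_z$ be the maximum of $|\alpha|$ on the class of $z$. By orthogonality of characters and the Sobolev--Gallagher inequality, the sum of $\fb^2$ over the classes is $O(Q^\kappa)$. Hence
\begin{equation}\label{bnorm}
\sum_{z\text{ reduced}}\fb_z^2\ll Z.
\end{equation}

Apply Cauchy's inequality and \eqref{RS} to the sum over $n$, and then Poisson summation modulo $p^\beta$. The dual frequency $j$ has the effect of replacing $d'$ by $d'+jc'$. We obtain
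\begin{equation}\label{cauchy}
\mathcal S\ll1+Q^\ve\frac{NK}Z|\Sigma|,\qquad\Sigma=\sum_{z\text{ reduced}}\ \sum_{z'}\alpha_z\bar\alpha_{z'}I_\infty I_p .
\end{equation}
Here, with $X=x_z-x_{z'}$ and $Y=y_z-y_{z'}$,
\[
I_\infty=\int_0^\infty2s\,W_z(s)\overline{W_{z'}(s)}\,e\big(K_\infty(Xs^2+2Ys)\big)ds,\quad I_p=\int_{1+p\ZZ_p}\psi_p\big(p^{-\beta}(Xs^2+2Ys)\big)ds .
\]
Thus \eqref{aim} will follow from
\begin{equation}\label{goal}
\Sigma\ll Z.
\end{equation}

Put $m=dc'-d'c$. By \eqref{xy},
\begin{equation}\label{X0}
X=X_0+\varpi(y_z+y_{z'})Y,\qquad X_0=-\Big(\frac{L^2}R,n_0\Big)\frac m{cc'},\qquad|X_0|\asymp\Big(\frac{|m|}R,|m|_p\Big).
\end{equation}
Given $(c,d)$ and $m$, the congruence $dc'\equiv m\pmod c$ leaves at most two pairs $(c',d')$. Each allows $O(1+J)$ values of $r'$. The pairs $(z,z')$ in $\Sigma$ represent all pairs modulo $(d,d')\mapsto(d+c,d'+c')$, so the same count holds with $z$ and $z'$ interchanged. By Cauchy's inequality, for any $\mathfrak u,\mathfrak u'\ge0$ that are periodic in $d$,
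\begin{equation}\label{schur}
\sum_{(z,z'):\ dc'-d'c=m}\mathfrak u_z\mathfrak u'_{z'}\ll Q^\eta J\,\|\mathfrak u\|_2\|\mathfrak u'\|_2,
\end{equation}
the norms being taken over reduced points.

\subsection{The terms with $m=0$}
Here $c'=c$, $d'=d$ and $r'=r+jc$, and
\begin{equation}\label{line}
|Y|\asymp(|j|/J,\,|j|_p).
\end{equation}
The terms with $j=0$ contribute $O(Z)$, by \eqref{bnorm}. If $j\ne0$, then $\prod_vK_v|Y|_v\gg K/J\gg Q^{1/4}$, so $K_v|Y|_v\gg Q^{1/8}$ at one of the places. By \eqref{X0}, the integral at that place has no stationary point, and it is negligible or zero.

\subsection{Analysis of the integrals}\label{amplitude}
Let $m\ne0$. The terms in which $|X_0|_\infty$ exceeds a large constant $C_2$ are negligible in total, by integration by parts. In general $|X_0|\ll|X|+|Y|$, whence
\begin{equation}\label{Ibound}
I_\infty I_p\ll\big(K|m||m|_p/R\big)^{-1/2}.
\end{equation}
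By \eqref{schur}, \eqref{Ibound} and \eqref{sizes}, the terms with $|X_0|_v\le2/H$ at some place contribute
\[
\ll Q^\eta ZJRK^{-1/2}H^{-1/2}\ll Z.
\]
We may therefore insert a cut-off in $X_0$, smooth at $\infty$ and sharp at $p$, supported on $1/H\le|X_0|\le2C_2$. Up to an error $O(Z)$, the sum $\Sigma$ becomes
\begin{equation}\label{Sigma1}
\Sigma_1=K^{-1/2}\sum_{z\text{ reduced}}\ \sum_{z'}\alpha_z\bar\alpha_{z'}\,\mathcal A(z,z')\,\psi_H\Big(-\Theta\frac{Y^2}X\Big),
\end{equation}
where $\mathcal A\ll H$ by \eqref{Ibound}.

The amplitude $\mathcal A$ is a compactly supported function of $X_0,y_z,y_{z'},u_z/N,u_{z'}/N$. Its derivatives of order $j$ in the real variables are $\ll_jH^{O(j+1)}$, and it is constant on $p$-adic balls of radius $H^{-O(1)}$. At a large place this follows from \eqref{gauss} or \eqref{gaussp}, because there $|\varpi|_v\le H^{-3}$ and $|X|_v\asymp|X_0|_v\ge1/H$. At any other place it is trivial, because $K_v\le H^9$.

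By Fourier inversion, $\mathcal A$ is thus a superposition of products of a unimodular function of $z$ and a unimodular function of $z'$, with total weight at most $H^{O(1)}$.

\subsection{The spacing of the points}
From now on
\[
\nu=\min\{1/60,\ (1/3-\kappa)/4\}.
\]
Call $z'$ a \emph{neighbour} of $z$ if $|X|,|Y|\le2\bQ^{-2\nu}$.

\begin{lem}\label{spacing}
Suppose that $J\le Q^{1/3-2\nu}$. The number of pairs of neighbours $(z,z')$, with $z$ reduced and in a given class, is $\ll ZQ^{-\kappa}\cdot Q^{1/3-4\nu+2\eta}$.
\end{lem}

\begin{proof}
By \eqref{line}, each $z$ has $O(1+JQ^{-2\nu})$ neighbours with $m=0$. This is acceptable, so let $m\ne0$. By \eqref{xy} and \eqref{X0},
\begin{equation}\label{close}
\big(|m|/R,|m|_p\big)\ll\bQ^{-2\nu},\qquad|\br'c'-\br c|\ll(ZT^{-2\nu},q^{-2\nu}).
\end{equation}
Write $rd-bc=r'd'-b'c'=P$, and put
\[
\begin{pmatrix}A&B\\m&D\end{pmatrix}=\begin{pmatrix}r'&b'\\c'&d'\end{pmatrix}\begin{pmatrix}d&-b\\-c&r\end{pmatrix}.
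\]
Then
\begin{equation}\label{rel}
AD-Bm=P^2,\quad Ar+Bc=Pr',\quad mr+Dc=Pc',\quad Ac'-mr'=Pc.
\end{equation}
With $\zeta=c'/c$, the last two relations give
\begin{equation}\label{quad}
m(r'c'-rc)=c^2(A\zeta^2-2P\zeta+D).
\end{equation}
These two relations, and hence \eqref{quad}, remain true when $r,r',A,D$ are replaced by $\br_\infty$, $\br'_\infty$, $\tilde A=A-m\omega q$ and $\tilde D=D+m\omega q$.

The pair $(z,z')$ is determined by $m,D,A,c,c'$. We fix $m$ and count the other four in this order. Put $E=|m|JT^{-\kappa}$ and $e_1=(mq_0,P)$. Let $r\equiv r_0c\pmod{q_0}$ on the given class.

We have $Pc'\equiv(D+mr_0)c\pmod{mq_0}$, so $D$ is fixed modulo $e_1$. Also $\tilde D=P\zeta-m\br_\infty/c$ lies in an interval of length $O(P+E)$. There are thus $O((P+E)/e_1)$ choices for $D$. Given $D$, the ratio $\zeta$ lies in an interval of length $O(\min(1,E/P))$.

Next, $\tilde A=P/\zeta+m\br_\infty'/c'$ lies in an interval of length $O(|m|J)$. By \eqref{rel}, $e_0=(m,P)$ divides $A$, $B$ and $D$, and
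\[
(A/e_0)(D/e_0)\equiv(P/e_0)^2\pmod{m/e_0}.
\]
The right side is a unit, so $A$ is determined modulo $m$. There are $O(1+J)$ choices for $A$.

There are $O(L)$ choices for $c$, and then $c'$ lies in one residue class modulo $|m|q_0/e_1$. Since $L=Q^{10}$, the intervals for $c'$ here and below are longer than the moduli. The count for our $m$ is therefore
\begin{equation}\label{count}
\ll\frac{P+E}{e_1}\,(1+J)\,L\cdot\frac{Le_1}{|m|q_0}\min\Big(1,\frac EP\Big)\ll(1+J)ZQ^{-\kappa}.
\end{equation}

We now use the second condition in \eqref{close}. Suppose that $E/P$ exceeds a large constant. Then $|\tilde A|\asymp|m|J$, and this is much larger than $P$. So the real form of \eqref{quad} confines $\zeta$ to an interval of length $O(T^{-2\nu})$, and \eqref{count} improves by the factor $T^{-2\nu}$. In the opposite case $|m|/R\ll T^{\kappa-1/3}\le T^{-4\nu}$.

Suppose that $|m|_p>q_0/P$. Then $m/e_0$, $A/e_0$ and $mq_0/e_1$ are prime to $p$, while $p\mid P/e_0$. By Hensel's lemma, \eqref{quad} confines $c'$ to $O(1)$ classes modulo a power of $p$ of size $\asymp q^{2\nu}$. So \eqref{count} improves, independently, by the factor $q^{-2\nu}$. In the opposite case $|m|_p\le q^{\kappa-1/3}\le q^{-4\nu}$.

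The number of $m\ne0$ with $|m|/R\le a_\infty$ and $|m|_p\le a_p$ is $O(Ra_\infty a_p)$. In every case each place thus contributes a factor $Q_v^{-4\nu}$. The total is $\ll(1+J)RZQ^{-\kappa-4\nu}$, and \eqref{sizes} completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm2}}

We show that
\begin{equation}\label{final}
\Sigma_1\ll H^{O(1)}Q^{-\sigma_1}Z
\end{equation}
for some $\sigma_1>0$ depending only on $\kappa$.

\subsection{The case $J\le Q^{1/3-2\nu}$}
Put $\mathcal N=H^4Q^{1/3}$, and call a point \emph{crowded} if it has more than $\mathcal NQ^{-4\nu}$ neighbours. By Lemma \ref{spacing}, each class contains $O(ZQ^{2\eta-\kappa}H^{-4})$ crowded reduced points. The sum of $\fb_z^2$ over all crowded reduced points is therefore $O(ZQ^{2\eta}H^{-4})$. By \eqref{schur}, the terms of \eqref{Sigma1} in which $z$ or $z'$ is crowded contribute
\[
\ll K^{-1/2}H\cdot Q^\eta JR\cdot ZQ^\eta H^{-2}\ll Z.
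\]
This is acceptable in \eqref{goal}. We discard these terms, and keep the notation $\Sigma_1$ for the rest.

Any product of two $2\nu$-boxes contains at most $\mathcal NQ^{-4\nu}$ of the remaining points $(x_z,y_z)$. Divide them into cells according to $x_z$, each of diameter $\asymp H^{-2}\bQ^{-\rho}$, where $\rho=\nu/100$. Each cell is paired with at most $H^{O(1)}Q^\rho$ cells on which $\mathcal A$ does not vanish identically. For every such pair of cells, $1/H\ll|X|_v\ll1$ at the large places.

On each pair of cells, separate the variables in $\mathcal A$ as in \S\ref{amplitude} and apply Proposition \ref{bilinear}. Only points with $-1\le d'/c'\le2$ occur. Summing over the cells by Cauchy's inequality and \eqref{bnorm}, we obtain
\[
\Sigma_1\ll H^{O(1)}K^{-1/2}\,Q^\rho\cdot\mathcal NQ^{-\rho-\sigma}Z\ll H^{O(1)}Q^{-\sigma}Z.
\]

\subsection{The case $J>Q^{1/3-2\nu}$}
Now $J>Q^{3/10}$. Call the set of points with given $(c,d)$ a \emph{line}. On a line, $r$ runs through $O(J)$ consecutive terms of a progression modulo $pc$. Each line is paired in \eqref{Sigma1} with $O(R)$ lines, and $X_0$ is constant on each pair of lines. Put
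\[
\Phi(y,y')=\frac{(y-y')^2}{X_0+\varpi(y^2-y'^2)}.
\]
After separating the variables in $\mathcal A$, it suffices by \eqref{sizes} and \eqref{bnorm} to show that on each pair of lines the matrix $\psi_H(-\Theta\Phi(y_z,y_{z'}))$ has norm $\ll H^{O(1)}JQ^{-1/200}$.

We apply Schur's test to the Gram matrix. Given $z_1$, by \eqref{line} there are $O(JQ^{-1/100})$ points $z_2$ on its line with $|y_1-y_2|_v\le Q^{-1/100}$ at some place; here $y_i=y_{z_i}$. It is therefore enough to prove, for all other $z_2$, that
\begin{equation}\label{linesum}
\sum_{z'}\psi_H\big(\Theta(\Phi(y_1,y_{z'})-\Phi(y_2,y_{z'}))\big)\ll H^{O(1)}JQ^{-1/100}.
\end{equation}

At a large place $|\varpi/X_0|_v\le H^{-2}$. Expanding the denominator of $\Phi$ gives
\[
\Phi(y_1,y')-\Phi(y_2,y')=\frac{y_1-y_2}{X_0}\big(y_1+y_2-2y'+\mathcal E(y')\big),
\]
where $\mathcal E$ is analytic and each of its Taylor coefficients is $O(H^{-2})$, uniformly so at $p$.

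Choose a power $p^s\asymp Q^{1/100}q^{1/6}$ and an integer $B\asymp JQ^{-1/6-1/50}$, so that $B\ge Q^{0.11}$. Apart from $O(JQ^{-1/100})$ terms, the range of $r'$ splits into progressions $r'+jp^sc'$ with $1\le j\le B$. On such a progression $y_{z'}$ is multiplied by $(1+w)^{-1/2}$, where
\[
w=jp^sc'/\br',\qquad|w|\ll Q^{-1/100}\bQ^{-1/6}.
\]
The phase in \eqref{linesum} is thus a cubic polynomial in $j$, up to an error $O(HQ^{-1/25})$ at each large place. At these places the coefficient of $w^3$ has size
\[
\asymp K_v\,|y_1-y_2|_v/|X_0|_v,
\]
which is $\gg K_vQ^{-1/100}$ and $\ll K_vH$. In the notation of \eqref{weyl}, it follows that
\[
H^{-O(1)}Q^{1/6-2/25}\ll\Lambda\ll H^2Q^{1/6}.
\]
By \eqref{weyl}, each progression contributes $\ll H^{O(1)}BQ^{-1/100}$. This proves \eqref{linesum}, and with it \eqref{final}.

\subsection{Conclusion}\label{conclusion}
Neither $\sigma_1$ nor the exponent of $H=Q^{6\eta}$ in \eqref{final} depends on $\eta$. For $\eta$ small enough in terms of $\kappa$, we therefore obtain \eqref{goal}. Hence, under \eqref{assume} and uniformly in $\omega$,
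\begin{equation}\label{done}
\mathcal S\ll NQ^{2/3-\eta+\ve}.
\end{equation}

It remains to remove the first two conditions in \eqref{assume}. Complex conjugation allows us to take $t\ge0$, since $\overline{g(-\bar z)}$ is a cusp form of the same weight and level.

If $\gamma<4$, then $q_0=1$. Take a primitive character $\chi_1$ modulo $p^4$, and expand $\chi\bar\chi_1$ in additive characters modulo $p^4$. This reduces us to $O(1)$ sums with the character $\chi_1$ and other values of $\omega$.

If $T<T_0:=q^{\eta/10}$, fix $V_0\in C_c^\infty(0,\infty)$ equal to $1$ on the support of $V$. For each of the $O(T_0)$ values of $h$, Fourier inversion gives
\[
x^{it+ih}V(x)=x^{2\pi iT_0}V_0(x)\int\phi_h(y)e(xy)\,dy,\qquad\|\phi_h\|_1\ll T_0.
\]
Applying \eqref{done} with $T_0$ and $\omega+y/N$ in place of $T$ and $\omega$, we get
\[
\mathcal S\ll T_0^3N(qT_0)^{2/3-\eta+\ve}\ll Nq^{2/3-\eta/2}.
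\]
Theorem \ref{thm2} follows with $\delta=\eta/4$.\qed

\section{Proof of Theorem \ref{thm1}}

Let $\tilde g$ be the image of $g$ under the Fricke involution. Since $(q,M)=1$ and $\gamma\ge2$, the function
\[
(q\sqrt M/2\pi)^s\,\Gamma\big(s+\tfrac{k-1}2\big)L(s,g\otimes\chi\chi')
\]
equals a constant of modulus one times the corresponding function at $1-s$, formed with $\tilde g$ and the primitive character $\overline{\chi\chi'}(\frac\cdot q)^{2k}$; see \cite[\S5]{Shi} and \cite{Kir}.

We use the approximate functional equation of \cite[Theorem 5.3]{IK}, whose proof needs no Euler product, with the test function $\exp(u^2)$. Insert a smooth dyadic partition of unity. The blocks with $N>\fC^{1+\ve}$ are negligible. In the others, move the contour to $\mathrm{Re}\,u=\ve$. This gives
\[
L(1/2+it+ih,g\otimes\chi\chi')\ll1+\fC^{O(\ve)}\sum_N\frac1{\sqrt N}\int_{\mathbb R}\Big|\sum_n\frac{\lambda_g(n)\chi\chi'(n)}{n^{it+ih}}V_y\Big(\frac nN\Big)\Big|e^{-|y|}dy,
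\]
plus a similar expression for the dual data. Here $N\le\fC^{1+\ve}$ runs over $O(\log\fC)$ values, and $V_y(x)=x^{-1/2-\ve-iy}V(x)$ for a fixed $V\in C_c^\infty(0,\infty)$.

The weights $V_y$ do not depend on $\chi'$ or $h$, and their derivatives grow polynomially in $y$. Minkowski's inequality and Theorem \ref{thm2} now give \eqref{main}, after a slight decrease of $\delta$. The term with $\chi'$ principal and $h=0$ gives \eqref{pointwise}.\qed

\end{document}
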